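\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\SpG}{\mathrm{Sp}_{G,\Q}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\RG}{R\Gamma}
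\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title{An Algebraic Model for Rational $G$-Spectra\\ for Every Compact Lie Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rational Equivariant Cohomology Theories}

Let $G$ be a compact Lie group. The $G$-equivariant cohomology theories with
values in rational vector spaces are represented by rational $G$-spectra, and
one would like an algebraic description of the homotopy theory $\SpG$ of these
objects. For finite $G$ the answer is a product over the conjugacy classes of
subgroups $H$, each factor consisting of modules over the group ring of the
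Weyl group $W_GH$. In positive dimension the subgroups are no longer
independent. A sequence of subgroups can converge to a larger one, and the
localisation theorem ties $K$ to $H$ whenever $H/K$ is a torus. Greenlees
conjectured that algebra suffices all the same \cite{Gre06}; see also
\cite{BBG,Gre26}.

\begin{conjecture}
For every compact Lie group $G$ there is a graded abelian category $\A(G)$, of
injective dimension equal to the rank of $G$, such that rational $G$-spectra
are Quillen equivalent to differential graded objects of $\A(G)$.
\end{conjecture}

We prove this conjecture, together with its symmetric monoidal refinement.

\subsection{Existing Work}

The finite case goes back to \cite{GM95,SS03} and the circle to
\cite{Gre99,Shi02}. Barnes's thesis \cite{Bar08} splits $\SpG$ along
idempotents of the Burnside ring, classifies the pieces for finite $G$, and
describes the cyclic part of $O(2)$-spectra as $SO(2)$-spectra with an
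involution. It leaves open the rest of the $O(2)$ case, monoidality, and more
general extensions of tori by finite groups. Monoidal models were later found
for finite groups \cite{Bar09} and the circle \cite{Bar16,BGKS}. Algebraic models
are now known for $O(2)$ \cite{Bar17}, $SO(3)$ \cite{Ked}, all tori \cite{GS18},
and the subgroups of $SU(3)$ and $Sp(2)$ \cite{Gre25a,Gre26}.

For general $G$ there are models for parts of the category: free spectra
\cite{GS14}, toral spectra \cite{Gre16,BGK}, and blocks on which all Weyl groups
are finite \cite{Gre25b}. Balchin, Barthel and Greenlees \cite{BBG} reconstruct
$\SpG$ from algebraic pieces, one for each subgroup, and identify formality of
the gluing as the missing step.

The shape of our model is the one Greenlees predicted. Sheaves over the space
of subgroups, the rings $\h^*(B(W_GK)_e)$ with their component groups, cotoral
flags with Euler classes inverted, and the objects $f_KN$ of
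Section~\ref{sec:conc} all come from his work \cite{Gre08,Gre16,Gre26}. The plan
of passing to algebra through a formal diagram of rings is that of Greenlees
and Shipley \cite{GS18}. The use of dualisable generators to build a monoidal
model structure follows \cite{Bar16}.

\subsection{Contents of this Paper}

The category $\A(G)$ is given explicitly in Definition~\ref{def:AG}. An object
assigns to each subgroup $K$ a module over $\h^*(B(W_GK)_e)$ with an action of
$\pi_0W_GK$. These modules form a sheaf in $K$, and they are identified along
cotoral inclusions once Euler classes are inverted.

\begin{mainthm}[\ref{thm:injdim}, \ref{prop:model} and \ref{thm:main}]
Let $G$ be any compact Lie group.
\begin{enumerate}
\item $\A(G)$ is a graded Grothendieck abelian category whose injective
dimension is exactly the rank of $G$.
\item $dg\A(G)$ is a symmetric monoidal model category whose weak equivalences
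are the homology isomorphisms.
\item Its underlying symmetric monoidal $\infty$-category is equivalent to
$\SpG$. In particular there is a zig-zag of Quillen equivalences between
rational $G$-spectra and $dg\A(G)$.
\end{enumerate}
\end{mainthm}

We also obtain a finite Adams spectral sequence and a classification of
$E_\infty$-algebras in $\SpG$ (Corollary~\ref{cor:final}). As far as we know,
the monoidal statement is new even for tori of rank at least two.

There are three new ingredients. First, a representation $V$ sends a subgroup
$H$ to the pointwise stabiliser of $V^H$. This approximates the space of flags
by finite groupoids, uniformly in $G$, and removes the need to classify
subgroups. Secondly, the diagram of cochains on the identity components of the
Weyl groups is formal. We prove this by averaging over maximal tori and then
applying a $\Q$-linear retraction $\R\to\Q$. Thirdly, the Atiyah--Segal
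completion theorem provides enough flat objects in $\A(G)$.

We do not treat commutative ring spectra with norm maps. Nor do we compare
$\A(G)$ with each of the earlier constructions for particular groups; the proof
uses none of those cases.

\subsection{Organisation of the Paper}

Section~\ref{sec:flags} contains the group theory. Sections~\ref{sec:alg} and
\ref{sec:conc} define $\A(G)$ and study the objects concentrated at one
subgroup. Formality is proved in Section~\ref{sec:formal}, and
Section~\ref{sec:compare} uses it to identify $\SpG$ with a derived category of
sheaves. Section~\ref{sec:homalg} finds generators and the injective dimension,
and Section~\ref{sec:class} completes the classification.

\section{Flags of Subgroups}\label{sec:flags}

We approximate flags of subgroups by a tower of finite groupoids. The
properties of this tower are collected in Lemma~\ref{lem:chains}.

Throughout, subgroups are closed, (co)homology is rational, modules are graded
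and $r=\rank G$. We write $H_e$ for the identity component of $H$ and $Z(H)$ for
its centre. We write $Z_H$ for the identity component of the centraliser of $H$
in $G$; its Lie algebra is $\fg^H$. We use the following standard facts freely
\cite{Bre}. Descending chains of subgroups stabilise. Every subgroup is an
isotropy group in some representation, and a representation has finitely many
orbit types. The Lie algebra of $N_GH$ is $\fh+\fg^H$. The components of
$(G/H)^K$ are orbits of $Z_K$. We also use that compact smooth $G$-manifolds,
and pairs of them, are finite $G$-complexes \cite{Ill}.

\begin{definition}
We call $K$ \textbf{cotoral} in $H$, written $K\preccurlyeq H$, if $K$ is normal
in $H$ and $H/K$ is a torus. A \textbf{flag} of length $n$ is a sequence
$F=(H_0\succcurlyeq\dots\succcurlyeq H_n)$. It is \textbf{degenerate} if it has
a repetition. For a monotone map $\theta\colon[k]\to[n]$ we put
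$\theta^*F=(H_{\theta(0)},\dots,H_{\theta(k)})$.
\end{definition}

If $K\preccurlyeq H$ then $\fh^H$ surjects onto $\fh/\mathfrak k$, so
$H=K\,Z(H)_e$. Thus $K\preccurlyeq H$ exactly when $H=KS$ for a torus $S$
centralising $K$, and the relation is transitive. Moreover $Z_H$ is the
centraliser of $S$ in $Z_K$, so $Z_H$ and $Z_K$ have the same rank.

Fix complex representations $V_1\subseteq V_2\subseteq\cdots$ of $G$ such that
$V_1$ contains $\fg\otimes\mathbb C$ and every irreducible occurs in some $V_m$.

\begin{definition}
Let $\cl_mH$ be the subgroup of $G$ fixing $V_m^H$ pointwise. We call $H$
\textbf{$m$-closed} if $\cl_mH=H$. A \textbf{chain of level $m$} is a sequence
of the form $\cl_mF=(\cl_mH_0,\dots,\cl_mH_n)$ with $F$ a flag. For a chain or
flag $E=(H_0,\dots,H_n)$ put
\[
N_GE=\bigcap_iN_GH_i,\qquad L_E=H_nZ_{H_0},\qquad W^e_E=L_E/H_n,\qquad
W^d_E=N_GE/L_E .
\]
\end{definition}

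The operation $\cl_m$ preserves inclusions and commutes with conjugation, and
$\cl_m\cl_{m'}=\cl_m$ for $m\leqslant m'$. The groups $H\leqslant\cl_mH$ have the
same fixed vectors in $V_m$, so $Z_{\cl_mH}=Z_H$. Each subgroup is $m$-closed for
all large $m$. Hence a flag is a chain of every sufficiently high level, whereas
a chain need not be a flag.

\begin{lemma}\label{lem:chains}
\begin{enumerate}
\item There are finitely many conjugacy classes of chains of given length and
level.
\item $W^e_E$ is the identity component of $N_GE/H_n$, so $W_E^d$ is finite.
\item If $E'$ has level $m'\geqslant m$ and $E=\cl_m\theta^*E'$, then
$L_{E'}\leqslant L_E$, and the induced map $W^e_{E'}\to W^e_E$ takes maximal tori
onto maximal tori.
\item A sequence of chains $E_m$ of level $m$ with $\cl_mE_{m+1}=E_m$ is
eventually constant, and its eventual value is a flag.
\end{enumerate}
\end{lemma}

\begin{proof}
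(1) Put $H_{-1}=G$. Each $H_i$ is an isotropy group for the action of $H_{i-1}$
on a sum of $\dim V_m$ copies of $V_m$. So there are finitely many choices for
it up to conjugation by $H_{i-1}$, and such a conjugation fixes the earlier
terms.

(2) Clearly $L_E\leqslant N_GE$. Let $\mathfrak n$ be the Lie algebra of $N_GE$.
Since $H_n$ is normal in $N_GE$ we have $\mathfrak n=\fh_n+\mathfrak n^{H_n}$.
Since $\mathfrak n\subseteq\fh_0+\fg^{H_0}$ we have
$\mathfrak n^{H_n}\subseteq\fh_0^{H_n}+\fg^{H_0}$. The groups $Z_{H_i}$ all have
the same rank, so a maximal torus $T_0$ of $Z_{H_0}$ is maximal in $Z_{H_n}$. The
subspace $\fh_0^{H_n}$ of $\fg^{H_n}$ is fixed by $T_0$, so it lies in
$\mathfrak t_0\subseteq\fg^{H_0}$. Hence $\mathfrak n=\fh_n+\fg^{H_0}$.

(3) The last term of $E'$ lies in the last term of $E$. Also
$Z_{H'_0}\leqslant Z_{H'_{\theta(0)}}=Z_{H_0}$ is an inclusion of maximal rank, and
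$W^e_{E'}$ and $W^e_E$ are quotients of these two groups.

(4) The terms decrease with $m$, so they stabilise at some
$E=(H_0,\dots,H_n)$. Take $m$ so large that $E_m=E$ and each $H_{i+1}Z(H_i)_e$ is
$m$-closed. Write $E=\cl_m(H_0',\dots,H_n')$ for a flag. As $Z_{H'_i}=Z_{H_i}$ we
have $Z(H_i')_e\leqslant Z(H_i)_e$, so
$H_i'=H'_{i+1}Z(H_i')_e\leqslant H_{i+1}Z(H_i)_e$. Taking closures gives
$H_i=H_{i+1}Z(H_i)_e$.
\end{proof}

\begin{corollary}\label{cor:compact}
Choose for each subgroup $H$ an integer $m(H)$ such that $H$ is $m(H)$-closed.
There is a finite set of subgroups $H$ such that every subgroup is conjugate to
some $K$ with $\cl_{m(H)}K=H$ for an $H$ in the set.
\end{corollary}

\begin{proof}
By (1) and (4), the set of conjugacy classes of subgroups is the inverse limit
of the finite sets of classes of $m$-closed subgroups. So it is compact, and the
given conditions define an open cover.
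\end{proof}

For a flag $F$, the torus $H_0/H_n$ is central in $W^e_F$ with quotient
$W^e_{H_0}$. As $W_F^e$ is a quotient of $Z_{H_0}$, a non-degenerate flag of
length $n$ satisfies
\begin{equation}\label{eq:rank}
n+\rank W^e_{H_0}\leqslant\rank W^e_F\leqslant\rank Z_{H_0}\leqslant r .
\end{equation}

\section{The Algebraic Category}\label{sec:alg}

We define $\A(G)$ inside a category of sheaves of modules. We then compute the
cohomology of such sheaves and introduce the finitely presented objects.

\subsection{Sheaves on Flags}

\begin{definition}
The category $\J$ has objects $(E,m)$, with $E$ a chain of level $m$. For
$m'\geqslant m$, a morphism $(E',m')\to(E,m)$ is a pair $(\theta,gL_E)$ with
$\cl_m\theta^*E'=gEg^{-1}$. There are no morphisms if $m'<m$. Composition is by
composing the monotone maps and multiplying in $G$, which is well defined by
Lemma~\ref{lem:chains}(3).
\end{definition}

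So a presheaf on $\J$ is a $G$-equivariant family $M(E,m)$, with $L_E$ acting
trivially on $M(E,m)$, together with transitive equivariant structure maps
$M(\cl_m\theta^*E',m)\to M(E',m')$. Its \textbf{stalk} at a flag $F$ is
$M_F=\colim_mM(F,m)$.

\begin{definition}
Let $e(E,m)$ be the Euler class of the complex $W^e_E$-representation
$U(E,m)=V_m^{H_n}/V_m^{H_0}$, and put
\[
\cO(E,m)=\h^*(BW^e_E)[e(E,m)^{-1}],\qquad R_F=\cO_F .
\]
\end{definition}

If $E=\cl_m\theta^*E'$ then $U(E,m)$ restricts to a summand of $U(E',m')$, so
$\cO$ is a presheaf of rings. For a single subgroup $K$ the ring
$R_K=\h^*(B(W_GK)_e)$ is polynomial on $\rank W^e_K$ generators. The cohomology
$\h^*(BT)$ of a maximal torus is finite and free over $\h^*(BW^e_E)$, and a
surjection of tori induces a polynomial extension. So by
Lemma~\ref{lem:chains}(3) \emph{all structure maps of $\cO$ are flat}.

The following notation will recur. Given a flag $F$, let $T$ be a maximal torus
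of $W^e_F$ with preimage $\hat T\leqslant G$. Put $A=\h^*(BT)$ and
$B=\h^*(BW^e_F)$. For $H_n\preccurlyeq H\leqslant\hat T$ let $\E_H\subseteq A$ be
the set of first Chern classes of the characters of $T$ that are non-trivial on
$H/H_n$. Every character of $\hat T$ occurs in some $V_m$, so
\begin{equation}\label{eq:torus}
A\otimes_BR_F=A[\E_{H_0}^{-1}].
\end{equation}

From now on presheaves are presheaves of $\cO$-modules. For $m'\geqslant m$ put
\[
\Pi_{m'}M(E,m)=\Big(\prod_{\cl_mE'=E}M(E',m')\Big)^{L_E},
\]
where $E'$ runs over chains of level $m'$. By Lemma~\ref{lem:chains} there are
finitely many $L_E$-orbits of such $E'$, and each stabiliser acts through a
finite group. So this expression is exact in $M$ and commutes with all limits
and colimits. The same applies to the similar expressions below.

\begin{definition}
A presheaf $M$ is a \textbf{sheaf} if each map $M(E,m)\to\Pi_{m'}M(E,m)$ is an
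isomorphism. We write $\Sh$ for the category of sheaves. For any presheaf put
$M^+=\colim_{m'}\Pi_{m'}M$.
\end{definition}

The presheaf $M^+$ is defined as soon as $M$ is given on all high enough levels.

\begin{lemma}\label{lem:sheaves}
Sheaves are closed under limits and colimits of presheaves. A sheaf with zero
stalks is zero. The functor $M\mapsto M^+$ is an exact left adjoint to the
inclusion of $\Sh$, and it does not change stalks. The category $\Sh$ has
enough projectives.
\end{lemma}

\begin{proof}
The first claim follows from the remarks above. A non-zero element of a sheaf
has a non-zero restriction to some chain of the next level. Iterating this and
using Lemma~\ref{lem:chains}(4), we find a flag at which its germ is non-zero.

Since $L_{E'}\leqslant L_E$ we have $\Pi_{m'}\Pi_{m''}=\Pi_{m''}$ for
$m'\leqslant m''$, so $M^+$ is a sheaf. Its stalk at $F$ is a colimit over pairs
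$m\leqslant m'$ in which the diagonal is cofinal, so it is $M_F$. The map
$M\to M^+$ is an isomorphism for sheaves, and the adjunction follows. Evaluation
at $(E,m)$ is exact on $\Sh$, so the sheaves associated to representable
modules are projective generators.
\end{proof}

\begin{definition}\label{def:AG}
The category $\A(G)$ is the full subcategory of $\Sh$ on those $M$ for which
\[
R_F\otimes_{R_{H_i}}M_{H_i}\longrightarrow M_F
\]
is an isomorphism for every flag $F=(H_0,\dots,H_n)$ and every $i$.
\end{definition}

By flatness $\A(G)$ is closed in $\Sh$ under kernels, colimits and extensions.
It is also closed under the tensor product $(M\otimes_\cO M')^+$. Exactness in
$\A(G)$ can be tested on the stalks at subgroups. The rank of $Z_{H_0}$ is
constant along morphisms of $\J$, so there is a splitting
\[
\A(G)=\A_0\times\dots\times\A_r ,
\]
where the objects of $\A_c$ vanish at $K$ unless $\rank Z_K=c$.

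\begin{example}
For finite $G$ all flags are constant, and $\A(G)$ is the product of the
categories of graded $\Q W_GH$-modules.

For $G=O(2)$ let $W$ be the group of order two. An object of $\A_0$ consists of
$\Q W$-modules $M_n$ for the dihedral groups, a vector space $M_\infty$ for
$O(2)$, and a germ map $M_\infty\to\colim_k\prod_{n\geqslant k}M_n^W$. An object
of $\A_1$ consists of $\Q[x]$-modules $M_n$ for the cyclic groups, a vector space
$M_\infty$ for $SO(2)$, a germ map $M_\infty\to\colim_k\prod_{n\geqslant k}M_n$, and
compatible isomorphisms $M_n[x^{-1}]\cong\Q[x^{\pm1}]\otimes M_\infty$. All of
this carries an involution with $x\mapsto-x$. These are the dihedral and cyclic
parts of \cite{Bar08,Bar17}.
\end{example}

\subsection{Derived Categories}

Inverting the homology isomorphisms of dg presheaves gives the
$\infty$-category $\D^{\mathrm{pre}}$ of $\cO$-modules in $\Fun(\J^{op},D(\Q))$.
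Let $\D$ be the corresponding $\infty$-category of dg sheaves. By
Lemma~\ref{lem:sheaves} it is the localisation of $\D^{\mathrm{pre}}$ at the
stalkwise equivalences. Stalks preserve colimits and derived tensor products,
so $\D$ is presentably symmetric monoidal with unit $\cO^+$.

Let $\D_\A\subseteq\D$ consist of the objects with homology in $\A(G)$. By
flatness these are the objects satisfying the derived form of
Definition~\ref{def:AG}, so $\D_\A$ is closed under colimits and tensor products.
We put $\RG M=\map_\D(\cO^+,M)$.

A chain complex of graded sheaves is a dg sheaf with one further grading. The
results of this section and the next hold for such complexes with the same
proofs. In that setting, maps in the derived category compute $\Ext_\Sh$.

For a sheaf $M$ put $\Gamma^nM=(\prod_EM(E,m))^G$, where $E$ runs over the chains
of length $n$ and level $m$. This is independent of $m$, exact in $M$ and
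cosimplicial in $n$. Write $\bar\Gamma^nM$ for the intersection of the kernels of
the codegeneracies.

\begin{lemma}\label{lem:sections}
For a dg sheaf $M$ we have $\RG M\simeq\Tot\Gamma^\bullet M$. If $M\in\A(G)$
vanishes at all non-degenerate flags of length $n$, then $\bar\Gamma^nM=0$. The
functor $\RG$ preserves colimits on $\D_\A$.
\end{lemma}

\begin{proof}
By adjunction $\RG M$ is the homotopy limit of $M$ over $\J^{op}$. Length and
level make $\J^{op}$ a category fibred in finite groupoids over
$\Delta\times\mathbb N$. Finite groups have no higher rational cohomology, so the
right Kan extension of $M$ to $\Delta\times\mathbb N$ is
$(n,m)\mapsto\Gamma^nM$. This is constant in $m$, which gives the first claim.

If $M\in\A(G)$ and $F'$ is obtained from $F$ by repeating a term, then
$M_{F'}\to M_F$ is an isomorphism. So an element of $\bar\Gamma^nM$ has zero germ
at each degenerate flag, and the second claim follows. By \eqref{eq:rank}, for
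$M\in\D_\A$ the complex $\bar\Gamma^nM$ is acyclic when $n>r$. Hence the
totalisation is a finite limit and preserves colimits.
\end{proof}

\subsection{Coherent Objects}

\begin{definition}
A presheaf $P$, given on the levels $m\geqslant m_0$, is \textbf{cartesian} if
$\cO(E',m')\otimes_{\cO(E,m)}P(E,m)\to P(E',m')$ is an isomorphism for every
morphism of $\J$ between those levels. A sheaf is \textbf{coherent} if it is
associated to a cartesian presheaf of finitely generated modules. It is
\textbf{locally free} if in addition each stalk $P_K$ is a free $R_K$-module.
\end{definition}

Coherent sheaves lie in $\A(G)$. For a coherent $P$ as above,
\begin{equation}\label{eq:near}
P_K=R_K\otimes_{R_H}P_H\qquad\text{whenever }\cl_mK=H\text{ and }m\geqslant m_0 .
\end{equation}

Cartesian dg presheaves are defined in the same way. They form the limit of the
symmetric monoidal $\infty$-categories of $\cO(E,m)$-modules. So one whose values
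are perfect, or invertible, gives a dualisable, or invertible, object of $\D$,
and its dual is computed objectwise. The homology of such an object is
coherent.

The rings $\cO(E,m)$ are regular. Hence a coherent $P$, viewed as a chain complex
in degree zero, has a dual $P^\vee$, and for $M\in\A(G)$
\begin{equation}\label{eq:ext}
\Ext^s_\Sh(P,M)=\h^s\RG(P^\vee\otimes M).
\end{equation}
The cohomology sheaves of $P^\vee\otimes M$ lie in $\A(G)$ and have stalks
$\Ext^j_{R_F}(P_F,M_F)$.

\begin{proposition}\label{prop:coherent}
Let $P$ be coherent.
\begin{enumerate}
\item Each $\Ext^s_\Sh(P,-)$ preserves filtered colimits in $\A(G)$.
\item If $P\in\A_c$ then $\Ext^s_\Sh(P,M)=0$ for $s>c$ and all $M\in\A(G)$.
\item The kernel, image and cokernel of a map of coherent sheaves are coherent.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:ext} and Lemma~\ref{lem:sections} there is a bounded spectral
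sequence
\[
\bar\Gamma^i\h^j(P^\vee\otimes M)\Longrightarrow\Ext_\Sh^{i+j}(P,M).
\]
This gives (1). If the $(i,j)$ term is non-zero, there is a non-degenerate flag
of length $i$ with $\Ext^j_{R_{H_0}}(P_{H_0},M_{H_0})\neq0$. Then
$j\leqslant\rank W^e_{H_0}$, and \eqref{eq:rank} gives $i+j\leqslant c$. This
proves (2).

For (3), a map $P\to P'$ is an element of the equaliser of
$\Gamma^0Q^+\rightrightarrows\Gamma^1Q^+$, where $Q$ is the cartesian presheaf of
objectwise homomorphisms. Since $\Gamma^nQ^+=\colim_m(\prod_EQ(E,m))^G$, the map
comes from a map of cartesian presheaves on high enough levels. Now use
flatness and the fact that the rings $\cO(E,m)$ are Noetherian.
\end{proof}

\section{Objects Concentrated at a Subgroup}\label{sec:conc}

We construct the objects of $\A(G)$ that belong to one conjugacy class of
subgroups, and compute their cohomology in Proposition~\ref{prop:conc}.

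An $R_K$-module is \textbf{torsion} if each element is killed by a power of the
augmentation ideal. The \textbf{fibre} of $M\in\D_\A$ at $K$ is
$\phi_KM=\Q\otimes^L_{R_K}M_K$.

\begin{lemma}\label{lem:detect}
If $M\in\A(G)$ vanishes at every $H\succcurlyeq K$ other than $K$, then $M_K$ is
torsion. If $M\in\D_\A$ has $M_K\not\simeq0$, then $\phi_HM\not\simeq0$ for some
$H\succcurlyeq K$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $W^e_K$, and let $\mathfrak p$ be a prime of $A$
other than the augmentation ideal. The linear forms in $\mathfrak p$ are the
annihilator of a non-trivial subtorus $H/K$ of $T$, and $\E_H$ is disjoint from
$\mathfrak p$. We have $R_{(H,K)}\otimes_{R_K}M_K\cong R_{(H,K)}\otimes_{R_H}M_H=0$.
So $(A\otimes_{R_K}M_K)_{\mathfrak p}=0$ by \eqref{eq:torus}, and $M_K$ is torsion.

For the second claim take $H\succcurlyeq K$ of maximal dimension with
$M_H\not\simeq0$. Then $\h_*M_H$ is torsion. Coning off the polynomial generators
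of $R_H$ one at a time keeps the homology non-zero, because a locally nilpotent
operator on a non-zero module is not invertible.
\end{proof}

By a \textbf{$K$-module} we mean an $R_K$-module $N$ with a compatible action of
$W^d_K$. It determines a $K'$-module $N_{K'}$ for each conjugate $K'$ of $K$.

\begin{definition}
For a sheaf $M$ and a $K$-module $N$, let $\delta_KM$ and $f_KN$ be the sheaves
associated to the presheaves whose values at $(E,m)$ are
\[
\Big(\prod_{K'}M((K',E),m)\Big)^{L_E}\quad\text{and}\quad
\Big(\prod_{K'}\cO((K',E),m)\otimes_{R_{K'}}N_{K'}\Big)^{L_E}.
\]
Here $m$ is large enough for $K$ to be $m$-closed, and $K'$ runs over the
conjugates of $K$ for which $(K',E)$ is a chain of level $m$.
\end{definition}

Both functors are exact. By Lemma~\ref{lem:chains}(1) and (4), the stalks at a
flag $F$ are
\[
(\delta_KM)_F=\Big(\prod_{K'\succcurlyeq H_0}M_{(K',F)}\Big)^{L_F},\qquad
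(f_KN)_F=\Big(\prod_{K'\succcurlyeq H_0}R_{(K',F)}\otimes_{R_{K'}}N_{K'}\Big)^{L_F}.
\]
In particular $(f_KN)_K=N$, and $(f_KN)_H=0$ unless $H$ is cotoral in a conjugate
of $K$.

The structure maps give a natural map $M\to\delta_KM$. For $M\in\A(G)$ we have
$\delta_KM\cong f_K(M_K)$. Indeed both sides receive a stalkwise isomorphism from
the presheaf formed in the same way from the modules
$\cO((K',E),m)\otimes_{R_{K'}}M(K',m)$. The resulting map $M\to f_K(M_K)$ is the
identity at $K$.

\begin{proposition}\label{prop:fK}
If $N$ is a torsion $K$-module then $f_KN\in\A(G)$. For $H$ not conjugate to $K$,
all the groups $\mathrm{Tor}^{R_H}_*(\Q,(f_KN)_H)$ vanish.
\end{proposition}

\begin{proof}
Fix a flag $F$, write $W=W^e_F$, and let $\Omega$ be the Weyl group of the maximal
torus $T$ in $W$. Subgroups $K'\succcurlyeq H_0$ correspond to subtori $K'/H_n$ of
$W$ containing $H_0/H_n$. Let $\Sigma_F$ be the set of conjugates $K'$ of $K$ with
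$H_0\preccurlyeq K'\leqslant\hat T$. Each $L_F$-orbit of conjugates
$K'\succcurlyeq H_0$ meets $\Sigma_F$ in one $\Omega$-orbit, so $\Sigma_F$ is
finite. We claim that evaluation at the members of $\Sigma_F$ induces an
isomorphism
\begin{equation}\label{eq:split}
A\otimes_B(f_KN)_F\ \cong\ \bigoplus_{K'\in\Sigma_F}A[\E_{K'}^{-1}]\otimes_{R_{K'}}N_{K'} .
\end{equation}

We treat one orbit at a time. Fix $K'\in\Sigma_F$ and put $S=K'/H_n$. Let
$\Omega'$ and $\Omega_S$ be the setwise and pointwise stabilisers of $S$ in
$\Omega$. The group $W^e_{(K',F)}$ is the centraliser of $S$ in $W$, and its Weyl
group is $\Omega_S$. The orbit of $K'$ contributes $Q^{\Omega'/\Omega_S}$ to
$(f_KN)_F$, where $Q=R_{(K',F)}\otimes_{R_{K'}}N_{K'}$. By \eqref{eq:torus}, the
product $\Delta\in A^{\Omega_S}$ of the roots of $W$ that are non-trivial on $S$
acts invertibly on $Q$. Consider the ring map
\[
A\otimes_BA^{\Omega_S}\longrightarrow\prod_{w\in\Omega/\Omega_S}A,\qquad
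a\otimes b\longmapsto(a\cdot wb)_w .
\]
Both sides are free of rank $|\Omega|$ over $A^{\Omega_S}$, and the source
surjects onto each factor. The stabiliser in $\Omega$ of a geometric point of
$\operatorname{Spec}A$ is generated by the reflections that it contains, so it
lies in $\Omega_S$ if $\Delta$ does not vanish at the point. Hence the kernels of
the projections become pairwise comaximal when $1\otimes\Delta$ is inverted. The
map then becomes surjective, and so bijective.

Thus $A\otimes_BQ$ is a direct sum indexed by $\Omega/\Omega_S$, whose $w$-summand
is $A[\E_{wK'}^{-1}]\otimes_{R_{wK'}}N_{wK'}$. The group $\Omega'/\Omega_S$ permutes
the summands freely. Taking invariants leaves one summand for each element of
$\Omega/\Omega'$, which proves \eqref{eq:split}.

Now we show that $R_F\otimes_{R_{H_i}}(f_KN)_{H_i}\to(f_KN)_F$ is an isomorphism.
We may first apply the faithfully flat functor $A\otimes_B-$. The group
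$\hat T/H_i$ is a maximal torus of $W^e_{H_i}$, so \eqref{eq:split} applies to the
flag $(H_i)$ with the same $\hat T$. The map becomes
\[
\bigoplus_{K'\in\Sigma_{(H_i)}}A[\E_{H_0}^{-1},\E_{K',i}^{-1}]\otimes_{R_{K'}}N_{K'}
\longrightarrow\bigoplus_{K'\in\Sigma_F}A[\E_{K'}^{-1}]\otimes_{R_{K'}}N_{K'},
\]
where $\E_{K',i}\subseteq\E_{K'}$ comes from the characters of $\hat T/H_i$.

If $K'$ does not contain $H_0$, some character of $\hat T/K'$ is non-trivial on
$H_0$. Its class acts invertibly on the $K'$-summand. It also acts locally
nilpotently, because $N$ is torsion and $\h^*(B(\hat T/K'))$ is finite over
$R_{K'}$. So that summand is zero. If $K'$ contains $H_0$ then $K'\in\Sigma_F$. A
character that is non-trivial on $K'$ is then either non-trivial on $H_0$ or a
character of $\hat T/H_i$, so the two $K'$-summands agree.

Finally take $F=(H)$ with $H$ not conjugate to $K$. On each summand of
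\eqref{eq:split} some linear form acts invertibly. This gives the last claim,
since $\Q\otimes^L_B-\simeq\Q\otimes^L_A(A\otimes_B-)$.
\end{proof}

\begin{proposition}\label{prop:conc}
Let $M\in\D_\A$ satisfy $\phi_HM\simeq0$ for all $H$ not conjugate to $K$. Then
$\RG M\simeq(M_K)^{W^d_K}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:detect} the module $\h_*M_K$ is torsion. The dg sheaf
$\delta_KM$ has homology $f_K(\h_*M_K)$. By Proposition~\ref{prop:fK} it lies in
$\D_\A$ and its fibres vanish away from the class of $K$. The map $M\to\delta_KM$
is an equivalence at $K$, so all fibres of its cone vanish. By
Lemma~\ref{lem:detect} it is an equivalence.

Now $\Gamma^n\delta_KM=\colim_m(\prod M((K',H_0,\dots,H_n),m))^G$, where the
product is over the chains of level $m$ that begin with a conjugate of $K$. This
cosimplicial object is augmented by $(M_K)^{W^d_K}$, the case $n=-1$ of the same
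formula. Repeating $K'$ gives an extra codegeneracy. The result follows from
Lemma~\ref{lem:sections}.
\end{proof}

Applying this to $P^\vee\otimes f_KN$ and using \eqref{eq:ext}, we obtain
\begin{equation}\label{eq:extf}
\Ext^s_\Sh(P,f_KN)\cong\Ext^s_{R_K}(P_K,N)^{W^d_K}
\end{equation}
for every coherent $P$ and every torsion $K$-module $N$.

\section{Formality}\label{sec:formal}

We show that the cochain algebras $C^*(BW^e_E)$ form a formal diagram over $\J$.
Formality for diagrams of \emph{pointed} Eilenberg--Mac Lane spaces is known;
see \cite{ST}. Our diagram comes with no coherent choice of base points, and
Step~2 below supplies a substitute. It uses the simplicial de Rham complex
\cite{Dup} and the classical averaging argument for the continuous cohomology
of a compact group.

Define a topological category $\tilde\J$ in the same way as $\J$, but with cosets
$gH_n\in G/H_n$ in place of $gL_E$. Its morphism spaces are compact manifolds. Let
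$p\colon\tilde\J\to\J$ be the projection.

More generally, let $p\colon\tilde{\mathcal I}\to\mathcal I$ be a functor from a
topological category to an ordinary one that is the identity on objects. We call
$p$ a \textbf{gerbe} if the fibre over each $\mathrm{id}_j$ is a compact Lie group
$\Lambda_j$, and each fibre of $\tilde{\mathcal I}(j',j)\to\mathcal I(j',j)$ is a
$\Lambda_j$-torsor under composition. The torsor condition says that $B\Lambda_j$
is cofinal in the comma category $p\downarrow j$. So the right Kan extension of a
presheaf $M$ with values in $D(\Q)$ is given by
\begin{equation}\label{eq:gerbe}
(p_*M)(j)\simeq M(j)^{h\Lambda_j}.
\end{equation}
Our functor $p$ is a gerbe with groups $W^e_E$.

\begin{theorem}\label{thm:formal}
The commutative algebra $p_*\Q$ in $\Fun(\J^{op},D(\Q))$ is equivalent to its
cohomology $(E,m)\mapsto\h^*(BW^e_E)$, by an equivalence inducing the identity on
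cohomology.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to tori.} For each object $j=(E,m)$ choose a maximal
torus $T_j$ of $W^e_j=W^e_E$. Let $\tilde\T\subseteq\tilde\J$ consist of the
morphisms $j'\to j$ whose induced homomorphism $W^e_{j'}\to W^e_j$ carries
$T_{j'}$ onto $T_j$. By Lemma~\ref{lem:chains}(3) and the conjugacy of maximal
tori, these morphisms meet each fibre of $p$ in a torsor for the normaliser of
$T_j$ in $W^e_j$.

Let $\T=\pi_0\tilde\T$. We obtain a gerbe $p'\colon\tilde\T\to\T$ with groups $T_j$,
and a gerbe $q\colon\T\to\J$ whose groups are the finite Weyl groups $\Omega_j$ of
these tori. Restriction gives a map of commutative algebras
$p_*\Q\to q_*p'_*\Q$. By \eqref{eq:gerbe} it induces
$\h^*(BW^e_j)\to\h^*(BT_j)^{\Omega_j}$, so it is an equivalence. The functor $q_*$
takes a strict presheaf of algebras with zero differential to its strict
$\Omega_j$-invariants. So it suffices to prove that $p'_*\Q$ is formal.

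\emph{Step 2: the unit $\Q\to p'_*\Q$ has a retraction in $\Fun(\T^{op},D(\Q))$.}
Let $X_\bullet(j)$ be the nerve of the topological category $p'\downarrow j$. It is
a simplicial manifold, strictly functorial in $j$, and $(p'_*\Q)(j)$ is its
complex of singular cochains. Extension of coefficients, the de Rham theorem
and projection onto $0$-forms give maps, natural in $j$,
\[
(p'_*\Q)(j)\longrightarrow C^*(X_\bullet(j);\R)\simeq\Tot\Omega_{\mathrm{dR}}^*(X_\bullet(j))
\longrightarrow C^\infty(X_\bullet(j)).
\]
The inclusion of the constants $\R\to C^\infty(X_\bullet(j))$ is a
quasi-isomorphism. To see this, let $t=(j,\mathrm{id})\in p'\downarrow j$. For any
object $x$ the morphisms $x\to t$ form a $T_j$-torsor. It carries an invariant
probability measure, and precomposition preserves these measures. So
\[
(hu)(x_0\to\dots\to x_{k-1})=\int u(x_0\to\dots\to x_{k-1}\xrightarrow{\,f\,}t)\,df
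\]
for $k\geqslant1$, together with $hu=u(t)$ for $k=0$, is an extra codegeneracy.

We have therefore constructed a map from $p'_*\Q$ to the constant presheaf $\R$
that restricts to the inclusion on $\Q$. Composing with a $\Q$-linear retraction
$\R\to\Q$ completes this step.

\emph{Step 3.} By Step 2 we have $p'_*\Q\simeq\Q\oplus\bar C$, where $\bar C$ has
cohomology in degrees at least two. Truncating $\bar C$ gives a map from the
strict presheaf $j\mapsto\h^2(BT_j)$, placed in cohomological degree two, to
$p'_*\Q$. It induces the identity on $\h^2$. Extend it to the free commutative
algebra, which in characteristic zero is the strict symmetric algebra. The
extension is an equivalence, since $\h^*(BT_j)$ is the symmetric algebra on
$\h^2(BT_j)$.
\end{proof}

\section{Comparison with Spectra}\label{sec:compare}

We construct a symmetric monoidal functor $\Psi\colon\SpG\to\D_\A$ and prove that
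it is an equivalence. From topology we need the Wirthm\"uller isomorphism
\cite{LMS} and the following universal property \cite[Appendix C]{GMe}. A
symmetric monoidal left adjoint from pointed $G$-spaces to a presentably
symmetric monoidal $\infty$-category, which makes all representation spheres
invertible, extends to a symmetric monoidal left adjoint on $G$-spectra.

\subsection{The Functor}

The assignment $(E,m)\mapsto G/H_n$ is a functor from $\tilde\J$ to the orbit
category. So a pointed $G$-space $X$ gives a presheaf
$C(X)\colon(E,m)\mapsto\tilde C_*(X^{H_n})$ on $\tilde\J$, and $C$ is symmetric
monoidal. Theorem~\ref{thm:formal} gives a map of commutative algebras
$p_*\Q\to\cO$. For a finite pointed $G$-complex $X$ put
\[
\Psi^0X=\cO\otimes_{p_*\Q}p_*C(X)\in\D^{\mathrm{pre}},\qquad\text{so that}\quad
\Psi^0X(E,m)\simeq\tilde C_*(X^{H_n})^{hW^e_E}[e(E,m)^{-1}].
\]

\begin{lemma}\label{lem:psi}
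The functor $\Psi^0$ is symmetric monoidal and preserves finite colimits. If the
isotropy groups of $X$ are $m_0$-closed, then $\Psi^0X$ is cartesian with perfect
values on the levels $m\geqslant m_0$. These values are invertible if $X$ is a
representation sphere.
\end{lemma}

\begin{proof}
Let $W$ be a connected compact Lie group. As $BW$ is simply connected, a local
system of complexes on $BW$ with finite-dimensional total homology is a finite
extension of shifts of the constant system. So on such systems the lax monoidal
functor $(-)^{hW}$ is strong monoidal and takes values in perfect
$C^*(BW)$-modules. For the same reason it takes restriction along a homomorphism
of connected groups to extension of scalars. This proves everything except that
$\Psi^0X$ is cartesian.

For that we may take $X=G/H_+$ with $H$ an $m_0$-closed subgroup, and consider a
morphism with $E=\cl_m\theta^*E'$. Write $W=W^e_{E'}$ and $E'=(H'_0,\dots,H'_{n'})$.
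Since the isotropy groups are $m$-closed, $X^{H_n}=X^{H'_{\theta(n)}}$, and this
contains $X^{H_0'}$. We must show that its inclusion in $X^{H'_{n'}}$ becomes an
equivalence after applying $\tilde C_*(-)^{hW}[e(E',m')^{-1}]$.

The quotient has finitely many cells. Each has type $W/J$, where $J$ is the
stabiliser of a point $x$ fixed by $H'_{n'}$ but not by $H'_0$. The group $G_x$ is
$m'$-closed and does not contain $H_0'$, so $V_{m'}^{G_x}$ is not contained in
$V_{m'}^{H_0'}$. Hence $U(E',m')^J\neq0$, and $e(E',m')$ restricts to zero in
$\h^*(BJ)$. As $C_*(W/J)^{hW}$ is a $C^*(BJ)$-module, it vanishes when this class is
inverted.
\end{proof}

Compose $\Psi^0$ with $\D^{\mathrm{pre}}\to\D$ and extend over filtered colimits to
all pointed $G$-spaces. By the lemma and the universal property we obtain a
symmetric monoidal left adjoint from $G$-spectra to $\D$. It factors through
rationalisation because $\D$ is $\Q$-linear, and it takes values in $\D_\A$. Call
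it $\Psi\colon\SpG\to\D_\A$. For a pointed $G$-space $X$ we have
\begin{equation}\label{eq:fibre}
\phi_K\Psi X\simeq\tilde C_*(X^K).
\end{equation}
For finite $X$ this is base change along $1\to W^e_K$, as in the proof of the
lemma. The general case follows by passing to colimits.

\subsection{The Equivalence}

For a subgroup $K$, let $\mathscr P$ be the family of proper subgroups of $K$. Put
$X_K=G_+\wedge_K\tilde E\mathscr P$ and $d=\dim W_GK$.

\begin{lemma}\label{lem:XK}
For $M\in\D_\A$ we have $\RG(M\otimes\Psi X_K)\simeq\Sigma^d\phi_KM$.
\end{lemma}

\begin{proof}
The space $(X_K)^H$ is contractible unless $H$ is conjugate to $K$. So by
\eqref{eq:fibre}, Proposition~\ref{prop:conc} applies to $M\otimes\Psi X_K$.

The space $X_K$ is the colimit of the finite complexes $G_+\wedge_KS^U$ with
$U^K=0$, each of which has $K$-fixed points $(W_GK)_+$. Hence
$(\Psi X_K)_K=C_*(W_GK)^{hW^e_K}$. This is a sum over the components of $W_GK$,
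which $W^d_K$ permutes simply transitively. By Poincar\'e duality each summand is
the $R_K$-module $\Sigma^d\Q$. Tensoring with $M_K$ and taking invariants gives the
result.
\end{proof}

\begin{theorem}\label{thm:sheafmodel}
The functor $\Psi\colon\SpG\to\D_\A$ is a symmetric monoidal equivalence.
\end{theorem}

\begin{proof}
We first show that $\map(\mathbb S,X)\to\RG\Psi X$ is an equivalence for all
$X\in\SpG$. Both sides preserve colimits, by Lemma~\ref{lem:sections}. The cofibre
sequences $G_+\wedge_KE\mathscr P_+\to G/K_+\to X_K$ and induction over subgroups
show that the $X_K$ generate $\SpG$. So it suffices to treat a shift of each $X_K$.

Let $Y_K=F_K(G_+,\tilde E\mathscr P)$ be the coinduction of the rational ring
$K$-spectrum $\tilde E\mathscr P$, and let $\tau=\fg/\mathfrak k$. The Wirthm\"uller
isomorphism gives $X_K\simeq F_K(G_+,S^\tau\wedge\tilde E\mathscr P)$. We have
$S^\tau\wedge\tilde E\mathscr P\simeq S^{\tau^K}\wedge\tilde E\mathscr P$ and
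$\dim\tau^K=d$, so $X_K\simeq\Sigma^dY_K$.

Now $\map(\mathbb S,Y_K)\simeq\Phi^K\mathbb S\otimes\Q$ is a copy of $\Q$, spanned by
the unit of the ring $Y_K$. By Lemma~\ref{lem:XK} with $M=\cO^+$, we also have
$\RG\Psi Y_K\simeq\Q$. So $\Psi Y_K$ is a non-zero ring, and its unit is non-zero.
The comparison map preserves units, and is therefore an equivalence.

Compact objects $X'$ of $\SpG$ are dualisable, and $\Psi$ preserves duals. Applying
the above to $DX'\wedge X$ gives $\map(X',X)\simeq\map(\Psi X',\Psi X)$. Passing to
colimits in $X'$ shows that $\Psi$ is fully faithful.

As $\Psi$ has a right adjoint, it remains to show that an object $M\in\D_\A$ with
$\map(\Psi X,M)\simeq0$ for all $X$ is zero. By duality $\RG(M\otimes\Psi X)\simeq0$
for compact $X$, and hence for all $X$. Taking $X=X_K$ shows that every fibre of
$M$ vanishes. So $M\simeq0$ by Lemma~\ref{lem:detect}.
\end{proof}

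We write $\pi^\A_*X=\h_*\Psi X$. For a finite $G$-complex $X$, the stalk of
$\pi_*^\A DX_+$ at $K$ is the Borel cohomology $\h^*_{W^e_K}(X^K)$.

\section{Generators and Injective Dimension}\label{sec:homalg}

We show that $\A(G)$ has enough locally free objects, that its $\Ext$ groups agree
with those of $\Sh$, and that its injective dimension is $r$.

\subsection{Locally Free Generators}

Grassmannians play the same role here as in Adams's treatment of universal
coefficient theorems. We use the Atiyah--Segal theorem \cite{AS}. For a finite
$T$-complex $Y$, it says that $\{K_T(Y)/I^k\}\to\{K(Y\times_TE^kT)\}$ is an
isomorphism of pro-groups, where $I$ is the augmentation ideal and the $E^kT$ are
the finite joins approximating $ET$.

The Chern character is a rational isomorphism on each $Y\times_TE^kT$, and the
cohomology of these spaces in a fixed degree stabilises. So the theorem implies
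that $\mathrm{ch}_k\colon K_T(Y)\otimes\Q\to\h^{2k}_T(Y)$ is surjective for every $k$.

\begin{proposition}\label{prop:generators}
Every object of $\A(G)$ is a quotient of a sum of locally free objects. In
particular $\A(G)$ is a Grothendieck category.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:sheafmodel} every object has the form $\pi^\A_*X'$, and $X'$ is
a filtered colimit of compact spectra. A compact spectrum is a retract of a
shift of $S^V\wedge DX_+$, for a representation $V$ and a finite $G$-complex $X$.
The sheaf $\pi_*^\A S^V$ is locally free. So it suffices to take $M=\pi^\A_*DX_+$ and
to show that each homogeneous $x\in M_K$ is in the image of a map from a locally
free object. Replacing $X$ by $S^1\times X$ if necessary, we may assume that $x$ has
even degree.

Let $T_0$ be a maximal torus of $Z_K$, of rank $c$. Put $\hat T=KT_0$ and
$T=\hat T/K$. By the surjectivity above, a non-zero multiple of the restriction
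$x|_T\in\h^*_T(X^K)$ is $\mathrm{ch}_k$ of the difference of a $T$-vector bundle and
a representation. So $x|_T$ is pulled back along a $T$-map $X^K\to\Gr$, where $\Gr$
is the manifold of all subspaces of some complex $T$-representation.

Up to homotopy $X$ is a finite $\hat T$-complex, and its cells outside $X^K$ have
isotropy groups $J$ that do not contain $K$. For large $m$, the
$\hat T$-representation $V_m/V_m^K$ has non-zero $J$-fixed vectors for each such
$J$. Let $U$ be a sum of many copies of it. Then $U^K=0$ and each
$(S^U\wedge\Gr_+)^J$ is highly connected. So our map extends to a $\hat T$-map
$X_+\to S^U\wedge\Gr_+$. Inducing up gives a $G$-map
\[
\alpha\colon G/\hat T_+\wedge X_+\longrightarrow Y=G_+\wedge_{\hat T}(S^U\wedge\Gr_+).
\]

Let $H$ be any subgroup with $\rank Z_H=c$. We claim that $(G/\hat T)^H$ and $Y^H$
have even cohomology. After conjugating $H$, it suffices to assume
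$H\leqslant\hat T$ and consider the component of $(G/\hat T)^H$ containing the
identity coset. The torus $T_0$ is central in $\hat T$, so it is a maximal torus
of $Z_H$ and $Z_H\cap\hat T=T_0$. The component is therefore the flag manifold
$Z_H/T_0$. The part of $Y^H$ above it is the Thom space of a complex vector bundle
on a fibre bundle over $Z_H/T_0$. The fibre is $\Gr^H$, a disjoint union of
products of Grassmannians. The claim follows.

Hence the Borel homology and cohomology of these spaces are free over $R_H$. So
the $\A_c$-components $Q$, $Q^\vee$ and $Q'$ of $\pi^\A_*(G/\hat T_+)$,
$\pi^\A_*D(G/\hat T_+)$ and $\pi^\A_*DY$ are locally free, and the first two are
dual to each other. By the K\"unneth theorem, $\alpha$ induces a map
$Q'\to Q^\vee\otimes M$. It has an adjoint $Q\otimes Q'\to M$.

The identity component of $(G/\hat T)^K$ is $W^e_K/T$, which gives a direct factor
$\h^*(BT)$ of $Q_K^\vee$. By construction some $y\in Q'_K$ has image in
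$Q_K^\vee\otimes M_K$ whose component in $\h^*(BT)\otimes_{R_K}M_K$ is $1\otimes x$.
Let $\lambda\in Q_K$ be the projection onto $\h^*(BT)$ followed by an $R_K$-linear
retraction onto $R_K$. Then $\lambda\otimes y$ maps to $x$.
\end{proof}

\subsection{Comparison of Ext Groups}

\begin{proposition}\label{prop:extcompare}
If $I$ is injective in $\A(G)$, then $\Ext^s_\Sh(M,I)=0$ for all $M\in\A(G)$ and
$s>0$. Hence $\Ext_{\A(G)}$ is the restriction of $\Ext_\Sh$.
\end{proposition}

\begin{proof}
Call $M\in\A(G)$ \emph{good} if, for all coherent $P$ and $s>0$, each class in
$\Ext^s_\Sh(P,M)$ is killed by some epimorphism $P'\to P$ with $P'$ coherent. For
$s=1$ this always holds. Indeed, the middle term of an extension lies in $\A(G)$,
so by Propositions~\ref{prop:generators} and \ref{prop:coherent}(1) it receives a
map from a coherent $P'$ that surjects onto $P$.

The long exact sequence now shows that if two terms of a short exact sequence
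are good, then so is the third. Good objects are closed under filtered colimits,
by Proposition~\ref{prop:coherent}(1). A torsion $K$-module $N$ embeds
equivariantly in the torsion submodule of $\Hom_\Q(R_K,N)$, which is injective over
$R_K$. So $N$ has a finite resolution by torsion $K$-modules that are injective
over $R_K$. By \eqref{eq:extf}, $f_KN$ is good.

We prove by induction on $d\geqslant-1$ that $M$ is good if it vanishes at all
subgroups of dimension greater than $d$. For $d=-1$ we have $M=0$. In general we
may assume that $M$ is a quotient of a coherent $P$. For each $H$, choose $m(H)$ so
large that all subgroups between $H_e$ and $H$ are $m(H)$-closed. If $M_H=0$, we
also require the finitely many generators of $P_H$ to map to zero in $M(H,m(H))$.

Suppose that $\cl_{m(H)}K=H$, $\dim K=d$ and $M_K\neq0$. Then $M_H\neq0$ by
\eqref{eq:near}, so $\dim H=d$ and $K=H$. By Corollary~\ref{cor:compact} there are
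therefore only finitely many conjugacy classes $K_1,\dots,K_t$ of dimension $d$ at
which $M$ is non-zero. Each $M_{K_i}$ is torsion by Lemma~\ref{lem:detect}. The
kernel and cokernel of $M\to\bigoplus_if_{K_i}(M_{K_i})$ vanish at all subgroups of
dimension at least $d$, so they are good. Hence $M$ is good.

In particular $I$ is good. We prove the proposition by induction on $s$. The case
$s=1$ holds because $\A(G)$ is closed under extensions. For coherent $P$, a class
in $\Ext_\Sh^{s+1}(P,I)$ is killed by some $P'\to P$. So it comes from
$\Ext_\Sh^s(\ker(P'\to P),I)=0$. For general $M$, choose an epimorphism from a sum
of coherent objects and use the same exact sequence.
\end{proof}

\subsection{The Injective Dimension}

\begin{lemma}\label{lem:noeth}
Every subobject $P'$ of a coherent object $P\in\A_r$ is coherent.
\end{lemma}

\begin{proof}
By Propositions~\ref{prop:generators} and \ref{prop:coherent}(3), $P'$ is the
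directed union of its coherent subobjects. Given $H$, choose one of these, $P''$,
with $P''_H=P'_H$. By Corollary~\ref{cor:compact} it suffices to find $m$ such that
$P''_K=P'_K$ whenever $\cl_mK=H$. If $\rank Z_H<r$ then both sides are zero, so
assume $\rank Z_H=r$.

Then $H$ centralises a maximal torus of $G$. That torus contains $H_e$, so $H_e$ is
a central torus of $H$. Choose $m$ so that the subgroups between $H_e$ and $H$ are
$m$-closed and \eqref{eq:near} holds for $Q=P/P''$. If $\cl_mK=H$ then $KH_e=H$, so
$K\preccurlyeq H$.

Use the notation of \eqref{eq:torus} for the flag $(H,K)$. Since $(P'/P'')_H=0$, the
module $A\otimes_{R_K}(P'/P'')_K$ vanishes when $\E_H$ is inverted. It is a
submodule of $A\otimes_{R_K}Q_K=A\otimes_{R_H}Q_H$, which is extended from the subring
$A'=\h^*(B(\hat T/H))$. Each element of $\E_H$ can be taken as one of the polynomial
generators of $A$ over $A'$, so it acts injectively on an extended module. Hence
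$(P'/P'')_K=0$.
\end{proof}

\begin{theorem}\label{thm:injdim}
The injective dimension of $\A(G)$ is the rank of $G$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:extcompare} we may compute $\Ext$ in $\Sh$. For the upper
bound, Baer's criterion reduces us to showing $\Ext^{r+1}(P/P',M)=0$ for $P\in\A_c$
coherent and $P'\subseteq P$. If $c=r$ then $P/P'$ is coherent by
Lemma~\ref{lem:noeth}, and Proposition~\ref{prop:coherent}(2) applies.

Suppose $c<r$. There are countably many conjugacy classes of subgroups, and each
$P'_K$ is finitely generated. So $P'$ is the union of an increasing sequence of
coherent subobjects $P_i$. The telescope
\[
0\longrightarrow\bigoplus_iP/P_i\longrightarrow\bigoplus_iP/P_i\longrightarrow P/P'\longrightarrow0
\]
and Proposition~\ref{prop:coherent}(2) give $\Ext^s(P/P',M)=0$ for $s>c+1$. This
includes $s=r+1$.

For the lower bound take $P=\pi^\A_*G_+$. Its stalk at the trivial group is a sum
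of shifted copies of $\Q$, permuted simply transitively by $\pi_0G$. By
\eqref{eq:extf}, $\Ext^r(P,f_1\Q)$ is a shift of $\Ext^r_{\h^*(BG_e)}(\Q,\Q)$, which
is non-zero.
\end{proof}

\section{The Classification}\label{sec:class}

We put a monoidal model structure on $dg\A(G)$ and show that it presents $\D_\A$.

\begin{proposition}\label{prop:model}
The category $dg\A(G)$ has a left proper, combinatorial, symmetric monoidal model
structure satisfying the monoid axiom. The weak equivalences are the homology
isomorphisms. The generating cofibrations are the inclusions $P\to CP$ of locally
free objects into their cones.
\end{proposition}

\begin{proof}
We check the hypotheses of Smith's theorem \cite[Theorem 1.7]{Beke}. The category
is locally presentable. The homology isomorphisms form an accessible class that
is closed under retracts and satisfies two out of three. Cofibrations are
monomorphisms, so acyclic cofibrations are closed under pushouts and transfinite
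composition, and left properness holds. If $f$ has the right lifting property
against the generating cofibrations, then $\Hom(P,f)$ is a quasi-isomorphism for
every locally free $P$. So every map from $P$ to the cycles of the cone of $f$
factors through the boundaries. By Proposition~\ref{prop:generators} the cone is
acyclic. Hence the model structure exists.

Locally free objects include the unit and are closed under shifts and tensor
products. So the unit is cofibrant, and a pushout product of cofibrations is a
cofibration. The stalk functors are monoidal, preserve colimits and jointly
detect weak equivalences. They take cofibrations to projective cofibrations of
dg $R_F$-modules. So the rest of the pushout product axiom and the monoid axiom
follow from the same axioms for dg $R_F$-modules.
\end{proof}

Let $D(\A(G))$ be the underlying symmetric monoidal $\infty$-category.

\begin{theorem}\label{thm:main}
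For every compact Lie group $G$ there are symmetric monoidal equivalences
\[
\SpG\xrightarrow{\ \Psi\ }\D_\A\longleftarrow D(\A(G)).
\]
The model category of rational orthogonal $G$-spectra is connected to $dg\A(G)$ by
a zig-zag of Quillen equivalences.
\end{theorem}

\begin{proof}
The first equivalence is Theorem~\ref{thm:sheafmodel}. The inclusion of $dg\A(G)$
into dg sheaves gives a lax symmetric monoidal functor to $\D_\A$. It is strong
monoidal on cofibrant objects, because these have cofibrant stalks. So it induces
an exact symmetric monoidal functor $\iota\colon D(\A(G))\to\D_\A$.

Let $I$ be injective in $\A(G)$, with zero differential. We claim that
\[
[M,I]\cong\Hom(\h_*M,I)
\]
in both categories. In $D(\A(G))$ this holds because chain homotopy classes of
maps to $I$ are given by this formula, which is invariant under homology
isomorphisms. In $\D_\A$ we use the conditionally convergent spectral sequence
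$\Ext^*_\Sh(\h_*M,I)\Rightarrow[M,I]_*$ coming from a projective resolution in
$\Sh$. It is concentrated on the zero line by Proposition~\ref{prop:extcompare}.

In either category, an embedding $\h_*M\to I$ is therefore realised by a map
$M\to I$. If $\h_*M$ is injective, we may choose this map to be an equivalence.
Otherwise its cofibre has homology of smaller injective dimension. By
Theorem~\ref{thm:injdim}, every object of either category is built from such
objects $I$ by finitely many cofibre sequences. Since $\iota$ is fully faithful on
the objects $I$, it is an equivalence.

Rational orthogonal $G$-spectra are Quillen equivalent to modules over a spectral
category \cite[Theorem 3.3.3]{SS03}, and these form a combinatorial model
category. Two combinatorial model categories with equivalent underlying
$\infty$-categories are connected by a zig-zag of Quillen equivalences \cite{Pav}.
This gives the last statement.
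\end{proof}

\begin{corollary}\label{cor:final}
Let $G$ be a compact Lie group.
\begin{enumerate}
\item For rational $G$-spectra $X$ and $Y$ there is a strongly convergent spectral
sequence
\[
\Ext^{s,t}_{\A(G)}(\pi^\A_*X,\pi^\A_*Y)\Longrightarrow[X,Y]^G_{t-s},
\]
concentrated in the rows $0\leqslant s\leqslant\rank G$.
\item The $\infty$-category of $E_\infty$-algebras in $\SpG$ is equivalent to that
of commutative algebras in $dg\A(G)$ with the homology isomorphisms inverted.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), realise an injective resolution of $\pi^\A_*Y$ of length at most $r$, as in
the last proof, and apply $[X,-]$.

For (2) we use \cite[Theorem 4.5.4.7]{Lur}. It identifies strict and $E_\infty$
commutative algebras in a combinatorial symmetric monoidal model category under
four hypotheses: left properness, the monoid axiom, generating cofibrations with
cofibrant domains, and that the $n$-fold pushout power of each cofibration is a
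projective $\Sigma_n$-cofibration. The first three are given by
Proposition~\ref{prop:model}. The fourth holds because, over $\Q$, a $\Sigma_n$-map
is an equivariant retract of the map induced from its underlying map.
\end{proof}

\end{document}
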